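\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Fcal{\mathcal F}
\def\Pcal{\mathcal P}
\def\Xtp{\mathcal X^{>0}}
\def\OG{\operatorname{OG}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\I{\mathbf i}
\def\Jbar{\bar J}

\begin{document}

\title{An exactly solvable random-bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the quenched free energy of an Ising ferromagnet on the square lattice with independent identically distributed couplings. If $\tanh^2(2J_e)$ has the $\operatorname{Beta}(\frac14,\frac14)$ law, then the free energy per site is $\frac12+\frac\pi4+\frac12\log2$. The result extends to a family of anisotropic self-dual models, and to the triangular and hexagonal lattices. The disorder comes from a measure on the positive orthogonal Grassmannian whose density is a product of powers of Pl\"ucker coordinates. Under this measure, the star--triangle move sends independent couplings to independent couplings. We combine this symmetry with the Lee--Yang theorem to show that the free energy solves a Dirichlet problem in a strip.
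\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In 1944, Onsager~\cite{Ons} found the free energy of the Ising model on the square lattice. At the self-dual temperature it equals $\frac2\pi\mathsf G+\frac12\log2$, where $\mathsf G$ is Catalan's constant. Baxter~\cite{Bax78,Bax82} later showed that the star--triangle relation leads to exact solutions on a large class of planar graphs, provided that the couplings satisfy rigid constraints.

In the \emph{random-bond} model the couplings are independent random variables, and these constraints fail. McCoy and Wu~\cite{MW} treated couplings that are random in one direction and repeated in the other, and expressed the free energy as an integral of Lyapunov exponents. Nishimori~\cite{Nis} found the internal energy, though not the free energy, of a spin glass on a special line of its phase diagram. For ferromagnets with independent couplings, Fisch~\cite{Fisch} observed that certain laws are self-dual, Dotsenko and Dotsenko~\cite{DD} predicted that weak disorder changes the critical behavior only by logarithms, and convergence of interfaces to $\mathrm{SLE}_3$ at weak disorder has recently been announced in~\cite{OAI}.

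None of these works evaluates a quenched free energy for disorder that is independent from edge to edge. Comets, Giacomin, and Greenblatt~\cite[Section~1.5]{CGG} record the folklore that the McCoy--Wu model is the only nontrivial exactly solvable disordered model. Solvable disorder is known for directed polymers~\cite{Sep}, and was recently found for dimers on the Aztec diamond~\cite{DVP}. For the Ising model, as far as we know, the following questions have remained open.
\begin{itemize}
\item Is there a nondegenerate law of independent positive couplings that is compatible with the star--triangle relation?
\item Is there such a law for which the quenched free energy of a two-dimensional lattice can be found in closed form?
\end{itemize}
We answer both in the affirmative; see Proposition~\ref{prop:YD} and Theorem~\ref{thm:main}.

The idea that leads to the model is due to Galashin and Pylyavskyy~\cite{GP}. Building on work of Lis~\cite{Lis}, they identify the boundary correlation matrix of a planar Ising network with a point of the totally nonnegative orthogonal Grassmannian. Networks related by star--triangle moves then become coordinate systems on one cell, and adding an edge becomes a hyperbolic rotation. This suggests defining the disorder on the cell itself, without reference to a graph. We take the density to be a product of powers of the cyclically consecutive Pl\"ucker coordinates. When the exponents have the right sum, the couplings are independent in each of these coordinate systems (Theorem~\ref{thm:density}).

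The star--triangle relation alone does not determine the free energy. In the inversion relation method~\cite{Str,Bax82}, one assumes in addition that the free energy is analytic and of moderate growth in a strip of the spectral parameter. Here a complex parameter turns the law of each coupling into a complex measure, and the total variation of the product grows exponentially with the number of edges. We deal with this by moving one row of edges to the boundary, where it acts as a magnetic field. The Lee--Yang theorem then allows us to replace a complex measure on real fields by a probability measure on imaginary fields (Proposition~\ref{prop:LY}), and the required bounds follow.

Our formulas hold at one temperature for each law, which on the square lattice is the self-dual one. We expect this temperature to be critical, but we neither prove nor use that.

Section~\ref{sec:main} contains the two main theorems, and Section~\ref{sec:consequences} states the related results for the star--triangle move and for other lattices. Section~\ref{sec:background} collects background. The measure on the Grassmannian is studied in Section~\ref{sec:measure}. Sections~\ref{sec:exchange} and~\ref{sec:complex} supply the combinatorial and the analytic parts of the free energy computation, which is completed in Section~\ref{sec:harmonic}. Some questions are listed in Section~\ref{sec:open}.

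\section{Main results}\label{sec:main}

\subsection{The random-bond Ising model}
For a finite graph $G=(V,E)$ with couplings $J:E\to\R_{>0}$, the partition function is
\[Z=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\sum_{e=\{v,w\}\in E}J_e\sigma_v\sigma_w\Big),\]
and $\langle\cdot\rangle$ is the expectation over spins. The symbol $\E$ denotes the expectation over the disorder.

\begin{definition}
For $a\in(0,1)$, let $\mu_a$ be the probability measure
\begin{equation}\label{eq:mu}
\mu_a(dJ):=\frac{4\sqrt\pi}{\Gamma(\frac a2)\Gamma(\frac{1-a}2)}\,\sinh(2J)^{a-1}\,dJ,\qquad J>0.
\end{equation}
A \emph{random network} is a graph with a \emph{parameter} $a_e\in(0,1)$ on each edge $e$ and with independent couplings $J_e\sim\mu_{a_e}$.
\end{definition}

Equivalently, $\tanh^2(2J)$ has the $\operatorname{Beta}(\frac a2,\frac{1-a}2)$ law. The Kramers--Wannier duality $J\mapsto J^*$, defined by $\sinh(2J)\sinh(2J^*)=1$, sends $\mu_a$ to $\mu_{1-a}$. Writing $\psi=\Gamma'/\Gamma$, we have
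\[\ell(a):=\int\log\sinh(2J)\,\mu_a(dJ)=\tfrac12\psi\big(\tfrac a2\big)-\tfrac12\psi\big(\tfrac{1-a}2\big)=-\ell(1-a).\]

\subsection{The free energy}
Give the horizontal edges of $\mathbb Z^2$ the parameter $a$ and the vertical edges the parameter $1-a$. This model is self-dual in law. Let $Z_N$ be the partition function of an $N\times N$ box. The \emph{quenched free energy} is
\[F_\square(a):=\lim_{N\to\infty}N^{-2}\,\E\log Z_N .\]
It is standard that this limit exists and is also the almost sure limit of $N^{-2}\log Z_N$. Define
\begin{equation}\label{eq:phi}
\varphi(a):=\frac14+\frac\pi8\tan\frac{\pi a}2+\frac{\pi a}4\cot\pi a+\frac a2\,\ell(a).
\end{equation}

\begin{theorem}\label{thm:main}
For all $a\in(0,1)$, we have
\[F_\square(a)=\varphi(a)+\varphi(1-a)+\tfrac12\log2 .\]
In particular, if the couplings of $\mathbb Z^2$ are independent with common density proportional to $\sinh(2J)^{-1/2}$, then the quenched free energy per site is
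\[F_\square(\tfrac12)=\frac12+\frac\pi4+\frac{\log2}2 .\]
\end{theorem}

The proof occupies Sections~\ref{sec:exchange}--\ref{sec:harmonic}.

\subsection{A measure on the orthogonal Grassmannian}\label{sec:OG}
Let $M=(m_{ij})$ be a symmetric $n\times n$ matrix with unit diagonal. Following~\cite{GP}, let $\widetilde M$ be the $n\times2n$ matrix with $\widetilde m_{i,2i-1}=\widetilde m_{i,2i}=1$ and
\[\widetilde m_{i,2j-1}=-\widetilde m_{i,2j}=(-1)^{i+j}\operatorname{sign}(i-j)\,m_{ij}\qquad\text{for }i\neq j.\]
Its row span $X(M)$ is isotropic for the form $v_1^2-v_2^2+\dots-v_{2n}^2$. Let $\Xtp_n$ be the set of $M$ for which all maximal minors of $\widetilde M$ are positive. The map $X$ identifies $\Xtp_n$ with the \emph{totally positive orthogonal Grassmannian} $\OG_{>0}(n,2n)$. For $1\le k\le n$, let $\Delta_k(M)$ be the minor of $\widetilde M$ in columns $k+1,\dots,k+n$.

Let $n\ge2$, and place points $d_1,\dots,d_{2n}$ counterclockwise on the boundary of a disk. An \emph{arrangement} consists of $n$ simple curves in the disk, called \emph{lines}, such that line $k$ joins $d_k$ to $d_{k+n}$, any two lines cross exactly once, and no three lines meet. Color the faces in a checkerboard pattern so that the face $b_i$ adjacent to the arc $d_{2i-1}d_{2i}$ is black. We obtain a planar graph whose vertices are the black faces and whose edges are the crossings. Its \emph{boundary correlation matrix} is $M=(\langle\sigma_{b_i}\sigma_{b_j}\rangle)$.

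Fix $a_1,\dots,a_n>0$ with $a_1+\dots+a_n=1$. Lines $i<j$ divide the disk into four sectors. To the sector adjacent to the arc from $d_i$ to $d_j$, and to the opposite sector, we assign the \emph{angle} $a_{ij}:=a_i+\dots+a_{j-1}$. The other two sectors get the angle $1-a_{ij}$. The parameter of an edge is the angle of the two white corners at the corresponding crossing.

\begin{theorem}\label{thm:density}
For every arrangement, the boundary correlation matrix of this random network has density proportional to
\[\prod_{k=1}^n\Delta_k(M)^{a_k-1}\]
with respect to the Lebesgue measure $dM=\prod_{i<j}dm_{ij}$ on $\Xtp_n$.
\end{theorem}

See Section~\ref{sec:measure} for the proof.

\begin{example}
For $n=2$ there is one edge, with parameter $a_2$. Put $m:=m_{12}=\tanh J$. Then $\Delta_1=1-m^2$ and $\Delta_2=2m$, so
\[\Delta_1^{a_1-1}\Delta_2^{a_2-1}\,dm=\Big(\frac{2m}{1-m^2}\Big)^{a_2-1}\frac{dm}{1-m^2}=\sinh(2J)^{a_2-1}\,dJ .\]
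\end{example}

\section{Consequences of the construction}\label{sec:consequences}

\subsection{The star--triangle move}
The \emph{normalized free energy} of a finite random network $G=(V,E)$ is
\[\Fcal(G):=\E\log Z-\frac14\sum_{e\in E}\ell(a_e)-\frac{|V|}2\log2 .\]
We use the same notation when some of the spins are fixed to $+1$. The first assertion below is the case $n=3$ of Theorem~\ref{thm:density}.

\begin{proposition}\label{prop:YD}
Let $G$ be a random network containing a triangle with vertices $1,2,3$, in which the side opposite to $i$ has parameter $a_i$. Suppose that $a_1+a_2+a_3=1$. Let $G'$ be obtained by replacing the three sides by a new vertex, joined to each $i$ by an edge with parameter $1-a_i$. Then the couplings of $G$ and $G'$ can be realized on one probability space so that the two Ising measures agree on the vertices of $G$. Moreover, $\Fcal(G)=\Fcal(G')$.
\end{proposition}

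\subsection{The triangular and hexagonal lattices}
Let $a_1,a_2,a_3>0$ with $a_1+a_2+a_3=1$. Give the three edge directions of the triangular lattice the parameters $a_i$, and those of the hexagonal lattice the parameters $1-a_i$.

\begin{corollary}\label{cor:lattices}
The quenched free energies per site of these two models are
\[F_{\rm tri}=\sum_{i=1}^3\varphi(a_i)+\frac{\log2}2,\qquad F_{\rm hex}=\frac12\sum_{i=1}^3\varphi(1-a_i)+\frac{\log2}2 .\]
\end{corollary}

We deduce this from Theorem~\ref{thm:main} at the end of Section~\ref{sec:harmonic}.

\begin{example}
For $a_1=a_2=a_3=\frac13$, the couplings are identically distributed. Since $\ell(\frac13)=-\frac\pi{2\sqrt3}-\log2$, we get
\[F_{\rm tri}=\frac34+\frac{\sqrt3\,\pi}8,\qquad F_{\rm hex}=\frac38+\frac{3\sqrt3\,\pi}{16}+\log2 .\]
\end{example}

\section{Background}\label{sec:background}

\subsection{Boundary correlations and zeros}
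Let $R_j(\alpha)$ be the matrix that agrees with the identity outside rows and columns $j,j+1$, where it has the block $\left(\begin{smallmatrix}\cosh\alpha&\sinh\alpha\\ \sinh\alpha&\cosh\alpha\end{smallmatrix}\right)$.

\begin{theorem}[{\cite[Theorems~2.3, 3.17, 3.22, and Section~5]{GP}}]\label{thm:GP}\leavevmode
\begin{enumerate}
\item For the graph of any arrangement, the map $J\mapsto M$ is a homeomorphism from $\R_{>0}^E$ to $\Xtp_n$.
\item Adjoining to a planar network a boundary spike at $b_i$ with coupling $J$ multiplies $X(M)$ on the right by $R_{2i-1}(2J^*)$. Adjoining an edge between $b_i$ and $b_{i+1}$, where $i<n$, multiplies it by $R_{2i}(2J)$.
\end{enumerate}
\end{theorem}
In terms of lines, the operation that gives $R_j$ adds a crossing next to $d_j$ and $d_{j+1}$. By sending couplings to infinity, part~(2) extends to networks in which some boundary vertices are identified.

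Let $\Pcal_n$ be the set of polynomials $P(z_1,\dots,z_n)$ that have degree at most one in each variable, have nonnegative coefficients, satisfy $P(1,\dots,1)=1$, and do not vanish when all $|z_i|<1$.

\begin{theorem}[{\cite{LY}}]\label{thm:LY}
For distinct vertices $v_1,\dots,v_n$ of a finite graph with positive couplings, the polynomial $\big\langle\prod_i z_i^{(1-\sigma_{v_i})/2}\big\rangle$ belongs to $\Pcal_n$.
\end{theorem}

\subsection{The measures $\mu_a$}
For complex $a$ with $0<\Re a<1$, formula~\eqref{eq:mu} defines a finite complex measure of total mass one that depends holomorphically on $a$. For $s\ge0$, the substitution $x=e^{-4J}$ gives
\begin{equation}\label{eq:r}
r(a,s):=\int e^{-2sJ}\mu_a(dJ)=\frac{\Gamma(\frac{1-a+s}2)\Gamma(\frac{1+a}2)}{\Gamma(\frac{1+a+s}2)\Gamma(\frac{1-a}2)}
=\exp\Big(-\int_0^\infty\frac{1-e^{-s\alpha}}{\alpha}\,\frac{\sinh a\alpha}{\sinh\alpha}\,d\alpha\Big).
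\end{equation}
To check the last equality, differentiate the logarithms in $s$ and use Gauss's integral for $\psi$. We likewise obtain
\begin{equation}\label{eq:Jbar}
\begin{split}
\Jbar(a)&:=\int J\,\mu_a(dJ)=\int_0^\infty\frac{\sinh ak}{2\sinh k}\,dk=\frac\pi4\tan\frac{\pi a}2,\\
\ell(a)&=\int_0^\infty\frac{e^{k/2}\sinh((a-\frac12)k)}{\sinh k}\,dk .
\end{split}
\end{equation}

\begin{lemma}\label{lemma:phi}
We have $\varphi(a)-\varphi(1-a)=\frac12\ell(a)$ and
\[\varphi(a)-\Jbar(a)=H_*(a):=-\int_0^\infty\frac{\sinh ak}{2(e^k+1)\sinh k}\,dk .\]
\end{lemma}
\begin{proof}
Set $w(k):=\frac1{2(1+e^{-k})\sinh k}$, so that $\Jbar(a)+H_*(a)=\int_0^\infty w(k)\sinh(ak)\,dk$. We have $w(k)=\frac1{4\sinh k}-\frac12\frac d{dk}\frac1{e^k+1}$. Integration by parts gives
\begin{align*}
\Jbar(a)+H_*(a)&=\frac\pi8\tan\frac{\pi a}2+\frac a2\int_0^\infty\frac{\cosh ak}{e^k+1}\,dk\\
&=\frac\pi8\tan\frac{\pi a}2+\frac a8\Big(\psi\big(1+\tfrac a2\big)+\psi\big(1-\tfrac a2\big)-\psi\big(\tfrac{1+a}2\big)-\psi\big(\tfrac{1-a}2\big)\Big).
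\end{align*}
This equals~\eqref{eq:phi} by the recurrence and reflection formulas for $\psi$. The first identity now follows from~\eqref{eq:Jbar} and $\sinh ak-\sinh((1-a)k)=2\cosh(\frac k2)\sinh((a-\frac12)k)$.
\end{proof}

\subsection{Cutting a network}\label{sec:cutting}
The function $\log Z$ is $1$-Lipschitz in each coupling. Suppose that all parameters belong to a fixed finite set. Then deleting an edge, deleting an isolated vertex, or fixing a spin of bounded degree changes $\Fcal$ by $O(1)$. We refer to these operations as \emph{cutting}.

For a doubly periodic random network, cut a very large region into translates of a given rectangle. This shows that $\Fcal$ has a limiting density, and that for any rectangle
\begin{equation}\label{eq:cut}
\Fcal=\text{density}\cdot\text{area}+O(\text{perimeter}).
\end{equation}
For dilates of a fixed polygon, the same holds with error $o(\text{area})$. For the square lattice with parameters $a$ and $1-a$, the density of $\Fcal$ per edge is
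\[f(a):=\tfrac12F_\square(a)-\tfrac14\log2=f(1-a).\]
We will work with the function
\[H(a):=f(a)+\tfrac14\ell(a)-\Jbar(a).\]
If $H=H_*$, then $f=\varphi-\frac14\ell$, and $F_\square(a)=f(a)+f(1-a)+\frac12\log2$ takes the value in Theorem~\ref{thm:main}.

\begin{lemma}\label{lemma:H0}
The function $H$ is continuous on $(0,1)$, and $H(a)\to0$ as $a\to0$.
\end{lemma}
\begin{proof}
Continuity follows from the Lipschitz property, since $a\mapsto\mu_a$ is continuous in the $L^1$ transportation distance. Keeping only the constant spin configuration gives a lower bound on $F_\square$, and deleting the horizontal edges gives an upper bound:
\[\Jbar(a)+\Jbar(1-a)\le F_\square(a)\le\Jbar(a)+\int\log(2\cosh J)\,\mu_{1-a}(dJ)\le\Jbar(a)+\Jbar(1-a)+r(1-a,1).\]
By~\eqref{eq:r} and~\eqref{eq:Jbar}, $F_\square(a)=\frac1{2a}+o(1)$ as $a\to0$. Since $\ell(a)=-\frac1a+\log2+o(1)$, the claim follows.
\end{proof}

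\section{From the orthogonal Grassmannian to independent couplings}\label{sec:measure}

We first treat $\OG_{>0}(3,6)$ directly, since we also need the ratio of the two partition functions.

\begin{proof}[Proof of Proposition~\ref{prop:YD}]
Throughout, $\{i,j,k\}=\{1,2,3\}$. Put $q_i:=m_{jk}-m_{ij}m_{ik}$, so that $(\Delta_1,\Delta_2,\Delta_3)=2(q_1,q_3,q_2)$. Consider the measure $\omega:=\prod_iq_i^{a_i-1}dM$ on $\Xtp_3$. By Theorem~\ref{thm:GP}, both the star and the triangle parametrize $\Xtp_3$.

Let the star have couplings $L_i$, and put $t_i:=\tanh L_i$ and $T:=t_1t_2t_3$. Its partition function is $Z_Y=16\prod_i\cosh L_i$, and $m_{jk}=t_jt_k$. Hence
\begin{equation}\label{eq:star}
q_i=t_jt_k(1-t_i^2)=\frac{2T}{\sinh2L_i},\qquad dM=2T\,dt_1dt_2dt_3=\frac{16T^2\,dL_1dL_2dL_3}{\prod_i\sinh2L_i}.
\end{equation}
Since $\sum_i(a_i-1)=-2$, the powers of $T$ cancel, and $\omega$ is proportional to $\prod_i\mu_{1-a_i}(dL_i)$.

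Let the triangle have couplings $K_i$, and put $s_i:=\tanh K_i$ and $S:=s_1s_2s_3$. Its partition function is $Z_\triangle=8(1+S)\prod_i\cosh K_i$, and $m_{jk}=(s_i+s_js_k)/(1+S)$. Hence
\begin{equation}\label{eq:triangle}
q_i=\frac{s_i(1-s_j^2)(1-s_k^2)}{(1+S)^2}=\frac{32\sinh2K_i}{Z_\triangle^2}.
\end{equation}
The Jacobian matrix of $K\mapsto M$ is the covariance matrix of $(\sigma_2\sigma_3,\sigma_1\sigma_3,\sigma_1\sigma_2)$. This vector takes four values, so the determinant is a constant times the product of their four probabilities. That product is $16Z_\triangle^{-4}$. The powers of $Z_\triangle$ cancel, and $\omega$ is proportional to $\prod_i\mu_{a_i}(dK_i)$.

We may therefore sample $M$ from $\omega$, normalized, and read off both $K$ and $L$ from it. The Boltzmann weights of the triangle and of the star, with the central spin summed out, are then even functions on $\{\pm1\}^3$ with the same correlations. Thus they are proportional, with ratio $Z_Y/Z_\triangle$. This proves the first assertion.

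We have $T=32Z_Y^{-2}\prod_i\sinh2L_i$. Comparing~\eqref{eq:star} with~\eqref{eq:triangle} gives
\[\frac{Z_Y^2}{Z_\triangle^2}=\frac{2\prod_i\sinh2L_i}{\sinh2K_1\,\sinh2L_1}.\]
Since $\ell(1-a)=-\ell(a)$, it follows that
\[\E\log\frac{Z_Y}{Z_\triangle}=\frac{\log2}2+\frac14\sum_i\big(\ell(1-a_i)-\ell(a_i)\big).\]
This is the identity $\Fcal(G)=\Fcal(G')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
A triangular face bounded by lines $i<j<k$ has angles $a_{ij}$, $a_{jk}$, and $1-a_{ik}$, whose sum is one. Flipping it is therefore a move as in Proposition~\ref{prop:YD}. Any two arrangements are connected by such flips~\cite{Rin}, so it is enough to treat one of them.

Start with the noncrossing chords joining $d_k$ to $d_{2n+1-k}$. They correspond to the network with no edges in which $b_i$ is identified with $b_{n+1-i}$. Its subspace is the row span of $[\,I\mid\Lambda\,]$, where $\Lambda$ is antidiagonal with entries $\pm1$. Define $n\times n$ matrices
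\[g_1:=I,\qquad g_k:=g_{k-1}R_{k-1}(\beta_{k,k-1})\cdots R_1(\beta_{k,1}),\qquad g:=g_n .\]
The indices of the factors form a reduced word for the longest permutation, so adding the corresponding crossings produces an arrangement. By Theorem~\ref{thm:GP}, $X(M)$ is the row span of $[\,g\mid\Lambda\,]$. Write $\alpha_{ij}$ for the variable $\beta_{k,p}$ at the crossing of lines $i<j$, and note that $p=j-i$. The $\alpha_{ij}$ are independent, with densities proportional to $(\sinh\alpha_{ij})^{a_{ij}-1}$.

The matrix $g$ belongs to the orthogonal group $O_n$ of the form $v_1^2-v_2^2+\dots\pm v_n^2$. We compute its Haar measure as one does for Euler angles. The last row of $g$ has entries
\[v_1=\prod_p\sinh\beta_{n,p},\qquad v_{j+1}=\cosh\beta_{n,j}\prod_{p>j}\sinh\beta_{n,p}.\]
The invariant measure on the quadric containing this row is
\[\frac{dv_2\cdots dv_n}{v_1}=\prod_p(\sinh\beta_{n,p})^{p-1}d\beta_{n,p}.\]
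The stabilizer of the last basis vector is $O_{n-1}$. By induction, the Haar measure is $dg=\prod_{i<j}(\sinh\alpha_{ij})^{j-i-1}d\alpha_{ij}$.

Next, for $k<n$, the ratio $\Delta_k/\Delta_n$ is the absolute value of the upper right corner minor of $g$ of size $n-k$. We have
\[\begin{pmatrix}\cosh\alpha&\sinh\alpha\\ \sinh\alpha&\cosh\alpha\end{pmatrix}
=\begin{pmatrix}1&0\\ \coth\alpha&1\end{pmatrix}
\begin{pmatrix}0&\sinh\alpha\\ -1/\sinh\alpha&0\end{pmatrix}
\begin{pmatrix}1&0\\ \coth\alpha&1\end{pmatrix}.\]
The word is reduced, so by the Bruhat decomposition $g$ differs from the product of the middle factors by lower unitriangular matrices on either side. These do not affect the corner minors. Therefore $\Delta_k/\Delta_n=\prod_{i\le k<j}\sinh\alpha_{ij}$, and the law of $g$ is proportional to
\begin{equation}\label{eq:law_g}
\prod_{k<n}(\Delta_k/\Delta_n)^{a_k-1}\,dg .
\end{equation}

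It remains to express $dg$ through $M$. In the coordinates $v_{2i-1}\pm v_{2i}$, the matrix $\widetilde M$ becomes $2[\,I\mid A\,]$, where $A$ is skew-symmetric with entries $\pm m_{ij}$. An isometry $\left(\begin{smallmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{smallmatrix}\right)$ of $\R^{2n}$ sends $A$ to $C^{-1}(\mathsf b+A\mathsf d)$, where $C:=\mathsf a+A\mathsf c$. The differential of this map is $dA\mapsto C^{-1}dA\,(C^{-1})^T$, with Jacobian $|\det C|^{1-n}$. If the isometry comes from $O_n$ acting on $v_1,\dots,v_n$, then it divides $\Delta_n$ by $\det C$. Thus $|\Delta_n|^{1-n}dM$ is invariant under right multiplication of $g$, and is a constant multiple of $dg$. Substituting this into~\eqref{eq:law_g}, we find that $\Delta_n$ appears with exponent $-(a_1+\dots+a_{n-1})=a_n-1$.
\end{proof}

\section{Exchanging rows and columns}\label{sec:exchange}

Let $x=(x_1,\dots,x_m)$ and $y=(y_1,\dots,y_{2n})$ be real vectors with $0<x_i-y_j<1$. We define a random network $G(x;y)$, which is a piece of the square lattice rotated by $45^\circ$. Its vertices are the pairs $(i,j)$ with $0\le i\le m$, $0\le j\le2n$, and $i+j$ even. For each $1\le i\le m$ and $1\le j\le 2n$, it has one edge, said to lie in \emph{row} $i$ and \emph{column} $j$:
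\begin{itemize}
\item if $i+j$ is even, the edge joins $(i-1,j-1)$ to $(i,j)$ and has parameter $x_i-y_j$;
\item if $i+j$ is odd, the edge joins $(i-1,j)$ to $(i,j-1)$ and has parameter $1-x_i+y_j$.
\end{itemize}
Let $G^+(x;y)$ be the same network with the spins $(m,j)$ fixed to $+1$. In this section the $x_i$ and $y_j$ take values in a fixed finite set, and the constants in $O(\cdot)$ depend only on that set.

The next lemma is Baxter's argument for commuting transfer matrices~\cite{Bax82}, in the form of the track exchange of~\cite{GM}.

\begin{lemma}\label{lemma:exchange}
Exchanging $x_i$ with $x_{i+1}$ changes $\Fcal(G(x;y))$ and $\Fcal(G^+(x;y))$ by $O(1)$. Exchanging $y_j$ with $y_{j+1}$ changes $\Fcal(G(x;y))$ by $O(1)$.
\end{lemma}
\begin{proof}
We may assume that $c:=x_{i+1}-x_i>0$. For $0\le j\le2n$, let $G_j$ be the network in which $x_i$ and $x_{i+1}$ are exchanged in columns $1,\dots,j$, and which has one extra edge, as follows. If $i+j$ is odd, the extra edge joins $(i-1,j)$ to $(i+1,j)$ and has parameter $c$. If $i+j$ is even, the vertex $(i,j)$ is split into two copies, incident to the edges in columns $j$ and $j+1$, respectively. The extra edge then joins the two copies and has parameter $1-c$.

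Suppose that $i+j$ is even. In $G_{j-1}$, the extra edge forms a triangle with the edges of column $j$ in rows $i$ and $i+1$. Its parameters are
\[c,\qquad x_i-y_j,\qquad 1-x_{i+1}+y_j,\]
and their sum is one. The corresponding star has parameters $1-c$, $1-x_i+y_j$, and $x_{i+1}-y_j$, on edges leading to $(i,j)$, $(i+1,j-1)$, and $(i-1,j-1)$, respectively. This gives $G_j$. If $i+j$ is odd, the same three edges of $G_{j-1}$ form a star with parameters $1-c$, $1-x_i+y_j$, and $x_{i+1}-y_j$, and replacing it by a triangle again gives $G_j$.

By Proposition~\ref{prop:YD}, $\Fcal(G_0)=\Fcal(G_{2n})$. Cutting off the extra edge in these two networks costs $O(1)$. No vertex $(m,j)$ is the center of a star in this process, so the argument applies to $G^+$ as well. The statement for columns follows by transposition.
\end{proof}

\begin{lemma}\label{lemma:additive}
Let $y=(y',y'',y',y'',\dots,y',y'')$. Then
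\[\Fcal(G^+(x;y))=n\sum_{i=1}^m\big(f(x_i-y')+f(x_i-y'')\big)+O(n+m^2).\]
\end{lemma}
\begin{proof}
Suppose first that all $x_i$ equal $x_0$. By~\eqref{eq:cut}, $\Fcal(G(x;y))=\gamma mn+O(m+n)$ for some $\gamma$. Sort the columns by $O(n^2)$ exchanges and cut the network into two homogeneous halves. This gives
\[\Fcal(G(x;y))=mn\big(f(x_0-y')+f(x_0-y'')\big)+O(m+n^2).\]
Letting $m\to\infty$ and then $n\to\infty$, we get $\gamma=f(x_0-y')+f(x_0-y'')$.

In general, sort the rows by $O(m^2)$ exchanges. At a cost of $O(n)$, release the fixed spins and cut the network into a bounded number of blocks on which $x_i$ is constant. Now apply the first case to each block.
\end{proof}

We use these lemmas to express second differences of $H$ through a single row on the boundary. For $u\in(0,1)$, a complex number $t$ with $|\Re t|<\min(u,1-u)$, and $P\in\Pcal_n$, define
\begin{equation}\label{eq:Q}
Q_P(u,t):=\frac1n\int\log P\big(e^{-2(J_1+J_1')},\dots,e^{-2(J_n+J_n')}\big)\prod_{i=1}^n\mu_{u+t}(dJ_i)\,\mu_{u-t}(dJ_i').
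\end{equation}
The function $\log P$ is bounded on $[0,1]^n$, so $Q_P$ is holomorphic in $t$. For real $t$, write $\delta_th(u):=h(u+t)+h(u-t)-2h(u)$.

\begin{proposition}\label{prop:boundary}
Let $u\in(0,1)$ and $\varepsilon>0$, and let $t_1,\dots,t_K$ be real numbers with $|t_l|<\min(u,1-u)$. Then there exist $n$ and a random polynomial $P\in\Pcal_n$ such that
\[\Big|\E\big[Q_P(u,t_l)-Q_P(u,0)\big]-\delta_{t_l}H(u)\Big|<\varepsilon\qquad\text{for }l=1,\dots,K.\]
\end{proposition}
\begin{proof}
Let $N$ be a large even integer, and put $m:=KN+2$ and $n:=N^3$. Let $y_j:=u-1$ for odd $j$ and $y_j:=-u$ for even $j$. For $\mathbf k\in\{0,\dots,N\}^K$, let $x(\mathbf k)\in\R^{m-1}$ consist of $k_1$ copies of $t_1$, then $k_2$ copies of $t_2$, and so on, followed by zeros. Put
\[S(\mathbf k,t):=\Fcal\big(G^+((x(\mathbf k),t);y)\big).\]
Since $f(a)=f(1-a)$, Lemma~\ref{lemma:additive} gives
\[S(\mathbf k,0)=2mnf(u)+n\sum_lk_l\,\delta_{t_l}f(u)+O(n).\]
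Choose $\mathbf k$ uniformly at random in $\{0,\dots,N-1\}^K$. By Lemma~\ref{lemma:exchange}, $S(\mathbf k,t_l)=S(\mathbf k+\mathbf e_l,0)+O(m)$, where $\mathbf e_l$ is the $l$-th basis vector. The average over $k_l$ telescopes, and we obtain
\begin{equation}\label{eq:telescope}
\tfrac1n\,\E\big[S(\mathbf k,t_l)-S(\mathbf k,0)\big]=\delta_{t_l}f(u)+O(1/N).
\end{equation}

Now consider row $m$, with $x_m=t$. As $m$ is even, there are $n$ vertices $(m-1,j)$. Each of them is joined to two fixed spins, by edges with couplings $J_i\sim\mu_{u+t}$ and $J'_i\sim\mu_{u-t}$. These edges make up the whole row. Let $P$ be the polynomial of Theorem~\ref{thm:LY} for these $n$ vertices in $G(x(\mathbf k);y)$. It is independent of the $J_i,J_i'$, and its law does not depend on $t$. With $h_i:=J_i+J_i'$, we have
\[Z\big(G^+((x(\mathbf k),t);y)\big)=Z\big(G(x(\mathbf k);y)\big)\,e^{h_1+\dots+h_n}\,P(e^{-2h_1},\dots,e^{-2h_n}).\]
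Hence the left-hand side of~\eqref{eq:telescope} equals
\[\E\big[Q_P(u,t_l)-Q_P(u,0)\big]+\delta_{t_l}\big(\Jbar-\tfrac14\ell\big)(u).\]
The result follows from the definition of $H$.
\end{proof}

\section{Complex parameters and imaginary fields}\label{sec:complex}

The goal of this section is to bound $Q_P$ for complex $t$, uniformly in $n$ and $P$.

\begin{proposition}\label{prop:LY}\leavevmode
\begin{enumerate}
\item For every compact interval $I\subset(0,1)$ and every $V>0$, there exist $\eta,C>0$ such that $|Q_P(u,t)-Q_P(u,0)|\le C$ for all $n$, all $P\in\Pcal_n$, all $u\in I$, and all $t$ in the rectangle
\[\Omega:=\{t:|\Re t|<\eta,\ |\Im t|<V\}.\]
\item There is an absolute constant $C_0$ such that $-C_0u\le Q_P(u,\I v)\le0$ for all $n$, all $P\in\Pcal_n$, all $u\in(0,\frac12]$, and all $v\in\R$.
\end{enumerate}
\end{proposition}

Here $Q_P(u,\I v)$ is real, because complex conjugation exchanges the roles of $J_i$ and $J'_i$. By~\eqref{eq:r}, the moments of $z=e^{-2(J+J')}$ with respect to $\mu_{u+t}\otimes\mu_{u-t}$ are
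\begin{equation}\label{eq:L}
L_t(k):=r(u+t,k)\,r(u-t,k)=\exp\Big(-\int_0^\infty\frac{1-e^{-k\alpha}}\alpha\,\gamma_t(\alpha)\,d\alpha\Big),
\end{equation}
where $\gamma_t(\alpha):=2\sinh(u\alpha)\cosh(t\alpha)/\sinh\alpha$. We show that they are also the moments of a probability measure on the unit circle. Representations of complex weights by probability measures in the complex domain have been studied in other contexts; see~\cite{Sal}. For $\tau\in\R\setminus\{0\}$, define
\[\nu_t(\tau):=\frac1\pi\int_0^\infty\frac{\Re \gamma_t(\alpha)+\frac\alpha\tau\Im \gamma_t(\alpha)}{\alpha^2+\tau^2}\,d\alpha,\qquad \nu_*(\tau):=\frac1{|\tau|(1+|\tau|)}.\]

\begin{lemma}\label{lemma:Levy}\leavevmode
\begin{enumerate}
\item For $k\ge0$, we have $L_t(k)=\exp\big(-\int_\R(1-e^{-\I k\tau})\,\nu_t(\tau)\,d\tau\big)$.
\item For $v\in\R$, the function $\nu_{\I v}$ is even and positive. If $u\le\frac12$, then $\nu_{\I v}\le2\pi u\,\nu_*$.
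\item Given $I$ and $V$, there exist $\eta,C>0$ such that $0\le\nu_t\le C\nu_*$ for all $u\in I$ and $t\in\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(1) follows from~\eqref{eq:L}, Fubini's theorem, and the identities
\[\int_\R\frac{1-e^{-\I k\tau}}{\pi(\alpha^2+\tau^2)}\,d\tau=\frac{1-e^{-k\alpha}}\alpha,\qquad
\int_\R\frac\alpha\tau\cdot\frac{1-e^{-\I k\tau}}{\pi(\alpha^2+\tau^2)}\,d\tau=\I\,\frac{1-e^{-k\alpha}}\alpha .\]

For part~(2), we use the classical Fourier integral
\[\frac{\sinh u\alpha}{\sinh\alpha}=\int_\R\cos(\xi\alpha)\,p_u(\xi)\,d\xi,\qquad p_u(\xi):=\frac{\sin\pi u}{2(\cosh\pi\xi+\cos\pi u)}>0 .\]
It gives $\gamma_{\I v}(\alpha)=2\int_\R\cos(\xi\alpha)\,p_u(\xi-v)\,d\xi$, and therefore
\begin{equation}\label{eq:nu}
\nu_{\I v}(\tau)=\frac1{|\tau|}\int_\R e^{-|\xi\tau|}\,p_u(\xi-v)\,d\xi .
\end{equation}
We have $\int p_u=u$, and $p_u\le\pi u/2$ when $u\le\frac12$. In that case $\nu_{\I v}(\tau)\le\min(u/|\tau|,\pi u/\tau^2)$, which proves~(2).

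For $u\in I$ and $|v|\le V$, the function $p_u(\xi-v)$ is uniformly bounded on $\R$ and uniformly positive on $[-1,1]$. So~\eqref{eq:nu} gives $c_1\nu_*\le\nu_{\I v}\le C_1\nu_*$ with $c_1>0$. Let $t=t_0+\I v$, where $|t_0|\le\frac12\min(u,1-u)$. Then
\[|\gamma_t(\alpha)-\gamma_{\I v}(\alpha)|\le2|t_0|\,\alpha\,e^{-(1-u)\alpha/2}.\]
The quantity $\alpha(1+\alpha/|\tau|)/(\alpha^2+\tau^2)$ is at most $2/|\tau|$, and for $|\tau|\ge1$ it is at most $\alpha(1+\alpha)/\tau^2$. Hence $|\nu_t-\nu_{\I v}|\le C_2|t_0|\,\nu_*$. Part~(3) follows by taking $\eta$ small.
\end{proof}

We need one more estimate. Write $\log_-x:=\max(0,-\log x)$.

\begin{lemma}\label{lemma:log}
The integral $\int_0^\infty\log_-\big|1-\kappa\sin^2(\tau/2)\big|\,\nu_*(\tau)\,d\tau$ is bounded uniformly in $\kappa\in\mathbb C$.
\end{lemma}
\begin{proof}
Replacing $\kappa$ by $|\kappa|$ does not decrease the integrand, so assume that $\kappa>0$. Fold the integral onto $(0,\pi)$ by periodicity and substitute $s=\sin(\tau/2)$. The result is at most a constant times
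\[\int_0^1\log_-|1-\kappa s^2|\,\frac{ds}{s\sqrt{1-s^2}} .\]
By scaling, the part with $s\le\frac12$ is at most $2\int_0^\infty\log_-|1-s^2|\,ds/s<\infty$. The part with $s\ge\frac12$ vanishes for $\kappa\ge8$. For $\kappa\le8$ it is bounded by H\"older's inequality, since $\log_-|1-\kappa s^2|$ is bounded in $L^3(\frac12,1)$ and $(1-s^2)^{-1/2}\in L^{3/2}(\frac12,1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LY}]
In both parts, Lemma~\ref{lemma:Levy} shows that $\nu_t\ge0$ and $\int\min(1,|\tau|)\,\nu_t\,d\tau<\infty$. Let $\tau_1(\theta),\dots,\tau_n(\theta)$, for $0\le\theta\le1$, be independent L\'evy processes with jump measure $\nu_t\,d\tau$, each equal to the sum of its jumps. Put $z_i(\theta):=e^{-\I\tau_i(\theta)}$, and write $\mathbf E$ for the expectation over these processes. Then $\mathbf E\,z_i(1)^k=L_t(k)$ for all integers $k\ge0$.

Fix $\rho\in(0,1)$. Since $P$ has no zeros in the open unit polydisk, the function $B(z):=\log P(\rho z)$ has a Taylor series with exponentially decaying coefficients. Integrating it term by term, we see that $\frac1n\mathbf E\,B(z(1))$ is the integral~\eqref{eq:Q} with $P(\rho\,\cdot)$ in place of $P$. By bounded convergence,
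\begin{equation}\label{eq:limit}
Q_P(u,t)=\lim_{\rho\to1}\tfrac1n\,\mathbf E\,B(z(1)).
\end{equation}
We will use the following consequence of $P\in\Pcal_n$. If all variables other than $z_i$ are fixed in the closed unit disk, then $B(z)=\text{const}+\log(1+\zeta z_i)$ for some $\zeta$ with $|\zeta|\le\rho$.

To prove~(1), change the variables from $0$ to $z_i$ one at a time. This gives
\[B(z)=\log P(0)+\sum_{i=1}^n\log(1+\zeta_iz_i),\]
where $|\zeta_i|\le\rho$ and $\zeta_i$ depends only on $z_1,\dots,z_{i-1}$. Expand the $i$-th logarithm in a power series and integrate over $z_i$ first. We obtain
\[\Big|Q_P(u,t)-\frac1n\log P(0)\Big|\le\sum_{k\ge1}\frac{|L_t(k)|}k .\]
By~\eqref{eq:r} and Stirling's formula, $|L_t(k)|=O(k^{-2u})$ uniformly for $u\in I$ and $t\in\Omega$. Since $0\in\Omega$, part~(1) follows.

The upper bound in~(2) follows from~\eqref{eq:limit}, because $|P|\le1$ on the closed polydisk. For the lower bound, we have
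\[\frac d{d\theta}\,\mathbf E\,B(z(\theta))=\sum_{i=1}^n\mathbf E\int_\R\big(B(z_1,\dots,z_ie^{-\I\tau},\dots,z_n)-B(z)\big)\Big|_{z=z(\theta)}\,\nu_{\I v}(\tau)\,d\tau,\]
as one checks on monomials. The integrand equals $\log(1+we^{-\I\tau})-\log(1+w)$ for some $w$ with $|w|\le\rho$. Recall that $\nu_{\I v}$ is even, and note that
\[(1+we^{\I\tau})(1+we^{-\I\tau})=(1+w)^2-4w\sin^2(\tau/2).\]
Thus the real part of the inner integral is
\[\int_0^\infty\log\Big|1-\frac{4w}{(1+w)^2}\sin^2\frac\tau2\Big|\;\nu_{\I v}(\tau)\,d\tau .\]
By Lemma~\ref{lemma:Levy}(2) and Lemma~\ref{lemma:log}, this is at least $-C_0u$. Integrating over $\theta$ gives
\[\Re\mathbf E\,B(z(1))\ge\log P(\rho,\dots,\rho)-C_0un .\]
Since $P(1,\dots,1)=1$, the claim follows from~\eqref{eq:limit}.
\end{proof}

\section{A Dirichlet problem for the free energy}\label{sec:harmonic}

\begin{lemma}\label{lemma:harmonic}
There is a real harmonic function $U(u,v)$ on the strip $(0,1)\times\R$, even in $v$, such that $U(u,0)=H(u)$ and
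\[|U(u,v)-H(u)|\le C_0u\qquad\text{for }u\le\tfrac12\text{ and }v\in\R.\]
\end{lemma}
\begin{proof}
Fix $I$ and $V$, take $\eta$, $C$, and $\Omega$ from Proposition~\ref{prop:LY}, and let $u\in I$. Choose a dense sequence $t_1,t_2,\dots$ in $(-\eta,\eta)$. Apply Proposition~\ref{prop:boundary} to $t_1,\dots,t_K$ with $\varepsilon=1/K$. The resulting functions $t\mapsto\E[Q_P(u,t)-Q_P(u,0)]$ are holomorphic on $\Omega$ and bounded by $C$. By Montel's theorem, a subsequence converges as $K\to\infty$ to a holomorphic function $W_u$ with $|W_u|\le C$. Since $H$ is continuous,
\begin{equation}\label{eq:W}
W_u(t)=H(u+t)+H(u-t)-2H(u)\qquad\text{for }t\in(-\eta,\eta).
\end{equation}

Equation~\eqref{eq:W} determines $W_u$. It follows that $W_u$ is even, that it is real on the imaginary axis, and that the functions obtained from different $I$ and $V$ agree on their common domain. Also, $W_u(t)$ is jointly continuous. Indeed, if $u'\to u$, then every subsequential limit of the bounded family $W_{u'}$ satisfies~\eqref{eq:W}. We define
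\[U(u,v):=H(u)+\tfrac12W_u(\I v).\]
The required bound follows from Proposition~\ref{prop:LY}(2).

Let $\chi$ be a smooth function supported in the interior of $I$. The function
\[A_\chi(t):=\int\chi(u)\big(H(u)+\tfrac12W_u(t)\big)\,du\]
is holomorphic on $\Omega$. For small real $t$, it equals $\frac12\int(\chi(u-t)+\chi(u+t))H(u)\,du$ by~\eqref{eq:W}. Thus $A_\chi''=A_{\chi''}$ for such $t$, and hence on all of $\Omega$. At $t=\I v$, this reads
\[\frac{d^2}{dv^2}\int\chi(u)\,U(u,v)\,du+\int\chi''(u)\,U(u,v)\,du=0 .\]
So the continuous function $U$ is a weak solution of the Laplace equation. It is harmonic by Weyl's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $H_*$ from Lemma~\ref{lemma:phi} is holomorphic for $|\Re a|<2$. For $0<u<1$ we have $|\Re H_*(u+\I v)|\le u$, since $\sinh uk\le u\sinh k$. Put
\[D(u,v):=U(u,v)-\Re H_*(u+\I v).\]
This function is harmonic on the strip and even in $v$. By Lemmas~\ref{lemma:H0} and~\ref{lemma:harmonic}, it is bounded for $u\le\frac12$, and it tends to zero as $u\to0$, uniformly in $v$.

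We have $D(u,0)=f(u)+\frac14\ell(u)-\varphi(u)$. By Lemma~\ref{lemma:phi} and the symmetry of $f$, this is invariant under $u\mapsto1-u$. Thus the harmonic function $D(u,v)-D(1-u,v)$ vanishes on the segment $v=0$ together with its normal derivative, and so it vanishes identically.

Consequently, $D$ is a bounded harmonic function on the whole strip, with zero boundary values on both sides. By the Phragm\'en--Lindel\"of principle, $D=0$. Therefore $H=H_*$, which implies the theorem as explained in Section~\ref{sec:cutting}. Finally, $\varphi(\frac12)=\frac14+\frac\pi8$ by~\eqref{eq:phi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
Take three families of $N$ parallel straight lines with unit spacing, in directions that differ by $60^\circ$. At a crossing of the two families other than the $i$-th, assign the angle $a_i$ to the acute corners and $1-a_i$ to the obtuse ones. A checkerboard coloring gives a random network as in Section~\ref{sec:OG}. When one family is translated, the network changes by flips of triangles with angles $a_1,a_2,a_3$. By Proposition~\ref{prop:YD}, $\Fcal$ does not change.

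The crossings of any two families fill a rhombus. When the three rhombi are disjoint, cutting gives $\Fcal=N^2\sum_if(a_i)+o(N^2)$. Now place the rhombi so that their centers are within distance $O(1)$ of each other and the lines form the kagome pattern in their intersection. Choose the coloring in which the hexagons of this pattern are black. The intersection occupies asymptotically three quarters of each rhombus and carries the triangular lattice. The rest of each rhombus carries a square lattice. If $f_{\rm tri}$ is the density of $\Fcal$ per site of the triangular lattice, then
\[\Fcal=\tfrac34N^2f_{\rm tri}+\tfrac14N^2\sum_if(a_i)+o(N^2).\]
Hence $f_{\rm tri}=\sum_if(a_i)$, and $F_{\rm tri}=\sum_i\big(f(a_i)+\frac14\ell(a_i)\big)+\frac12\log2$.

Applying Proposition~\ref{prop:YD} to every upward triangle gives the hexagonal lattice, with two sites for each site of the triangular lattice. Therefore $2F_{\rm hex}=\sum_i\big(f(1-a_i)+\frac14\ell(1-a_i)\big)+\log2$. Both formulas now follow from $f+\frac14\ell=\varphi$.
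\end{proof}

\section{Open problems and further directions}\label{sec:open}

Theorem~\ref{thm:density} gives the joint law of all boundary correlations of an arbitrarily large disordered network. We do not know how to extract the law of one entry from it.

\begin{problem}
Find the asymptotics of the moments of $m_{ij}$ as $n\to\infty$. Do they exhibit logarithmic corrections of the kind predicted in~\cite{DD}?
\end{problem}

The ratio of Gamma functions in~\eqref{eq:r} has the form of the scattering matrix of kinks in the Gross--Neveu model~\cite{SW}. This is consistent with the replica description of the random-bond model, and suggests that more than the mean of $\log Z$ can be computed.

\begin{problem}
Find $\lim N^{-2}\log\E Z_N^s$ for real $s$ near zero, and in particular the limit of $N^{-2}\operatorname{Var}\log Z_N$.
\end{problem}

The deterministic solutions of the star--triangle relation have an elliptic deformation, which moves the model away from the self-dual temperature.

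\begin{question}
Are the measures $\mu_a$ the only absolutely continuous laws for which the star--triangle move preserves independence? Is there a solvable disorder in the ordered phase?
\end{question}

\end{document}
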